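\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{appendix,amsthm,amsmath,amssymb,enumerate,natbib,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\one}{\mathds{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Cumulant bounds and hyperscaling for the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the hyperscaling relation $\delta=(5-\eta)/(1+\eta)$ for the critical nearest-neighbour Ising model on $\Z^3$. The exponents are defined as lower limits, so no regularity of the model is assumed. The proof reads cumulants as weights of clusters and compares them with tree diagrams. Its main step holds for every finite ferromagnet: the total fourth cumulant is at least a universal constant times the tree diagram, with one power of the bubble in the denominator. In particular, the magnetization on $\Z^3$ is at most $C(h^{1/5}+(\beta-\beta_c)_+^{1/4})$. We also bound the cumulants of all orders from both sides, with the correct factorial growth. If the two-point function satisfies Fisher's relation, these bounds show that all gap exponents, and the exponent of the Lee--Yang gap, equal $(\gamma+3\nu)/2$.
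\end{abstract}

\section{Introduction}
At the critical point of the Ising model on $\Z^d$, the two-point function is expected to decay like $|x|^{-(d-2+\eta)}$, and the magnetization in a small field $h$ to behave like $h^{1/\delta}$. The scaling theory of the 1960s \citep{Widom1965} predicts that below four dimensions
\begin{align}\label{eq_hyper}
2-\eta=d\,\frac{\delta-1}{\delta+1}.
\end{align}
It also predicts that the field derivatives of the pressure diverge with a single gap exponent $\Delta$, given by $2\Delta=\gamma+d\nu$, where $\gamma$ and $\nu$ are the exponents of the susceptibility and the correlation length. Relations that contain the dimension are called hyperscaling relations. They fail for $d>4$, and for $d=3$ they were once disputed even numerically \citep{Baker1977}.

One inequality in each relation is classical. \citet{BG1969} and \citet{Fisher1969} showed that the left-hand side of \eqref{eq_hyper} is at most the right-hand side, and \citet{GJ1975} obtained the corresponding upper bound on the fourth cumulant. In the plane, \citet{CGN2014} proved $\delta=15$, and \citet{BCS2026} recently compared the Lee--Yang gap with the mass gap. For $d\ge4$, \citet{AF1986} proved $\delta=3$. For $d=3$, \citet{ADS2015} proved that the magnetization is continuous, without a rate, and \citet{DP2025} proved $\eta\le1/2$. However, the missing half of \eqref{eq_hyper} requires a lower bound of the right order on a cumulant. Planar crossing arguments are not available on $\Z^3$, and the estimates of \citet{AF1986} lose too much when the bubble diagram diverges. We are not aware of an earlier proof of \eqref{eq_hyper} for $d=3$, even assuming that the exponents exist.

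The template for our upper bound on cumulants of all orders comes from the statistics of point processes. \citet{TKBW2026} analyze Hawkes processes without any mixing estimate. They use the cluster representation, in which a cumulant is the weight of the clusters containing all its arguments and is therefore a sum over trees \citep{JHR2015}. Summing along the edges and counting the trees gives the bound $C^s(s-1)!$ at order $s$. In this paper, we carry that tree counting over to the Ising model in Appendix~\ref{app_all}. The proof of \eqref{eq_hyper} also compares cumulants with trees, with random current clusters in place of branching clusters and the two-point function on the edges of the trees. These clusters contain loops, so trees overcount them, and the main task is to bound the overcounting. Our contributions are as follows.

\begin{enumerate}
\item We prove a reverse form of the tree diagram bound of \citet{Aizenman1982} on every finite graph (Proposition~\ref{prop_tree}). One step adapts a symmetry argument that \citet{LPS2003} used for loop-erased random walks.
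\item We deduce a differential inequality for the magnetization, and from it \eqref{eq_hyper} for $d=3$ (Theorem~\ref{thm_hyper}). We also obtain power-law upper bounds on the magnetization for $d=3$, and an upper bound with the predicted logarithmic correction for $d=4$. These results are unconditional.
\item We prove two-sided factorial bounds on the cumulants of all orders (Theorem~\ref{thm_all}). For $d=3$ they reduce the relation $2\Delta=\gamma+3\nu$, at every order, to Fisher's relation $\gamma=(2-\eta)\nu$. We do not prove Fisher's relation.
\end{enumerate}

Section~\ref{sect_prelim} introduces the model and states the cumulant bound on which the paper rests. Section~\ref{sect_main} derives the consequences for the magnetization and the gap exponents, and Section~\ref{sect_disc} discusses what remains open. The cluster and tree arguments are given in the Appendices.

\section{Ising ferromagnets and preliminary notation}\label{sect_prelim}
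We begin with finite graphs and arbitrary couplings. This generality is needed, because the cumulant bound will be applied to random subgraphs of the lattice.

\begin{definition}[Ising ferromagnet]
Let $(V,E)$ be a finite graph with couplings $J_e\ge0$. For $h\ge0$, let $\langle\cdot\rangle_h$ be the expectation on $\{-1,1\}^V$ with weights proportional to
\[
\exp\Big(\sum_{\{x,y\}\in E}J_{xy}\sigma_x\sigma_y+h\sum_{x\in V}\sigma_x\Big).
\]
The mean magnetization is $\mu(h)=|V|^{-1}\sum_x\langle\sigma_x\rangle_h$.
\end{definition}

\begin{definition}[Cumulants, susceptibility and bubble]
Let $\kappa(x_1,\dots,x_n)$ be the joint cumulant of $\sigma_{x_1},\dots,\sigma_{x_n}$ at $h=0$. It vanishes for odd $n$. Put
\[
G(x,y)=\langle\sigma_x\sigma_y\rangle_0,\qquad \chi(v)=\sum_{x\in V}G(v,x),\qquad B(v)=\sum_{x\in V}G(v,x)^2 .
\]
For $K\subset V$, we write $\kappa_K$, $G_K$, $\chi_K$, $B_K$ for these quantities on the subgraph induced by $K$. They are set to zero when an argument lies outside $K$.
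\end{definition}

\begin{proposition}\label{prop_tree}
For every finite Ising ferromagnet,
\[
\frac1{16}\sum_{v\in V}\frac{\chi(v)^4}{B(v)}\le\sum_{x,y,z,t\in V}|\kappa(x,y,z,t)|\le2\sum_{v\in V}\chi(v)^4 .
\]
\end{proposition}

The upper bound is the tree diagram bound of \citet{Aizenman1982}. The lower bound is proved in Appendix~\ref{app_tree}.

\begin{remark}
The quantity $\chi(v)^4$ is the weight of a tree with four leaves and branch point $v$. The fourth cumulant measures the event that two random paths meet, whereas the tree diagram counts meeting points of the larger clusters that contain those paths. The bubble bounds the mean number of such points seen from one of them. The difficulty is to show that a meeting of the clusters leads, with probability bounded below, to a contribution to the cumulant.
\end{remark}

On $\Z^d$ we take $J_e=\beta$ for nearest-neighbour edges and use the infinite-volume limit with free boundary conditions. Let $|x|$ be the maximum norm, $\Lambda_r=\{x:|x|\le r\}$, and $\beta_c$ the critical point. We write $G(x)=G(0,x)$, $\chi=\chi(0)$, $B=B(0)$ and
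\[
M(\beta,h)=\langle\sigma_0\rangle_h,\qquad U_n=\sum_{x_2,\dots,x_n\in\Z^d}|\kappa(0,x_2,\dots,x_n)| .
\]

\begin{example}[The Ising chain]
For $d=1$, one has $M=\sinh h/(\sinh^2h+e^{-4\beta})^{1/2}$. Hence $\chi=e^{2\beta}$ and $U_4=3\chi^3-\chi$, while $B=\cosh2\beta$. As $\beta\to\infty$, $U_4B/\chi^4\to3/2$. The power of the bubble in Proposition~\ref{prop_tree} therefore cannot be lowered.
\end{example}

We use the following known results.
\begin{enumerate}[(F1)]
\item For nonnegative fields, correlations are nonnegative and increase with each coupling and each field (Griffiths' inequalities; see \citealp{FV2017}), and third cumulants of spins are nonpositive \citep{GHS1970}. Along the boxes $\Lambda_r$, it follows that $\mu(h)\to M(\beta,h)$ and $|\Lambda_r|^{-1}\sum_v\chi_{\Lambda_r}(v)\to\chi$.
\item On $\Z^d$, $G(x)\le G(|x|e_1)$, and $G(x)\le G(y)$ whenever $|x|\ge d|y|$ \citep{MMS1977}.
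\item For $d\ge3$ and $\beta\le\beta_c$, $G(x)\le C(1+|x|)^{2-d}$. This is the infrared bound of \citet{FSS1976} combined with (F2).
\item For $d=3$ and $\beta=\beta_c$, $B=\infty$ \citep{DP2025}.
\item For vertices that need not be distinct, $(-1)^{k-1}\kappa(x_1,\dots,x_{2k})$ is nonnegative \citep{Shlosman1986} and increases with each coupling \citep[Theorem 1]{CJN2023}.
\item On a finite graph, $\langle\exp(z\sum_x\sigma_x)\rangle_0=\prod_j(1+z^2/a_j^2)$ with $0<a_1\le a_2\le\cdots$ \citep{LY1952,JN2024}.
\end{enumerate}
The letters $c$ and $C$ denote positive constants that may change from line to line and never depend on the volume.

\section{The critical isotherm, higher cumulants and their exponents}\label{sect_main}
Proposition~\ref{prop_tree} concerns zero field, whereas $\delta$ concerns positive fields. Section~\ref{sect_diff} connects the two. Section~\ref{sect_iso} proves \eqref{eq_hyper}, and Section~\ref{sect_gap} treats cumulants of all orders.

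\subsection{A differential inequality for the magnetization}\label{sect_diff}
In the cluster representation, the vertices that are not connected to the field carry a zero-field model on a random set $K$. The average susceptibility of that model is $\mu'(h)$, and its average fourth cumulant is at most $4\mu(h)/h^3$. Proposition~\ref{prop_tree} then gives the following result, proved in Appendix~\ref{app_diff}.

\begin{theorem}[Differential inequality]\label{thm_diff}
Consider a finite Ising ferromagnet. Let $\varphi:(0,\infty)\to(0,\infty)$ be such that $s^3/\varphi(s)$ is nondecreasing and $B_K(v)\le\varphi(\chi_K(v))$ for all $v\in K\subset V$. Then for every $h>0$,
\[
\mu(h)\ge\frac{h^3}{64}\,\frac{s^4}{\varphi(s)},\qquad\text{where } s=\frac{\mu'(h)}2 .
\]
\end{theorem}

On the lattice, an upper bound on the two-point function supplies $\varphi$.

\begin{lemma}\label{lem_bubble}
Suppose $G(x)\le A(1+|x|)^{-a}$ on $\Z^d$, with $0<a\le d/2$. For $v\in K\subset\Z^d$,
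\[
B_K(v)\le\begin{cases}C\chi_K(v)^{(d-2a)/(d-a)},& a<d/2,\\ C\log(e+\chi_K(v)),& a=d/2,\end{cases}
\]
where $C$ depends only on $A$, $a$ and $d$.
\end{lemma}
\begin{proof}
By (F1), $G_K\le G$. Thus, for $r\ge1$,
\[
B_K(v)\le A^2\sum_{|x|\le r}(1+|x|)^{-2a}+Ar^{-a}\chi_K(v).
\]
Since $\chi_K(v)\ge1$, we may take $r=\chi_K(v)^{1/(d-a)}$.
\end{proof}

\subsection{Hyperscaling on the critical isotherm}\label{sect_iso}
The next theorem translates between the decay of $G$ and the growth of $M$, with no loss beyond constants. Part (a) is the new direction. Parts (b) and (c) are forms of the Buckingham--Gunton inequality, which we prove for completeness.

\begin{theorem}\label{thm_transfer}
Fix $d$ and $\beta$. Let $0<a<2d$ and $\theta=a/(2d-a)$.
\begin{enumerate}[(a)]
\item If $a<d/2$ and $G(x)\le C(1+|x|)^{-a}$ for all $x$, then $M(\beta,h)\le C'h^\theta$ for all $h>0$.
\item If $M(\beta,h)\le Ch^\theta$ for all $h>0$, then $G(x)\le C'(1+|x|)^{-a}$ for all $x$.
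\item If $G(x)\ge c(1+|x|)^{-a}$ for all $x$, then $M(\beta,h)\ge c'h^\theta$ for $0<h\le1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), put
\[
p=4-\frac{d-2a}{d-a}=3+\frac a{d-a}.
\]
Theorem~\ref{thm_diff} and Lemma~\ref{lem_bubble} give $\mu\ge ch^3(\mu')^p$ in every box. This means that $(\mu^{1-1/p})'\le Ch^{-3/p}$. In a finite box $\mu(0)=0$, and $p>3$, so integration gives $\mu(h)\le Ch^{(p-3)/(p-1)}$. The exponent equals $\theta$. Letting the box grow proves (a).

For the other two parts, let $X=\sum_{x\in\Lambda_r}\sigma_x$ and $v_r=\langle X^2\rangle_0$. By symmetry, $\langle Xe^{hX}\rangle_0=\langle X\sinh hX\rangle_0\ge hv_r$. By the sign of the third cumulants in (F1), $\langle e^{hX}\rangle_0\le e^{h^2v_r/2}$. Removing the field outside $\Lambda_r$ lowers the magnetization, so $|\Lambda_r|M(\beta,h)\ge hv_re^{-h^2v_r/2}$. In particular,
\begin{align}\label{eq_BG}
M(\beta,v_r^{-1/2})\ge e^{-1/2}\,\frac{v_r^{1/2}}{|\Lambda_r|}.
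\end{align}

Under the hypothesis of (b), \eqref{eq_BG} gives $v_r\le Cr^{2d/(1+\theta)}=Cr^{2d-a}$ for $r\ge1$. For $|x|\ge2d$, take $r=\lfloor|x|/(2d)\rfloor$. Then $|\Lambda_r|^2G(x)\le v_r$ by (F2), and (b) follows.

Under the hypothesis of (c), $v_r\ge cr^{2d-a}$. The smallest $r\ge1$ with $v_r\ge h^{-2}$ therefore satisfies $r\le Ch^{-2/(2d-a)}$. By monotonicity and \eqref{eq_BG}, $M(\beta,h)\ge ch^{-1}r^{-d}\ge c'h^\theta$.
\end{proof}

For $d=3$ and $\beta=\beta_c$, define $\eta$ and $\delta$ by
\begin{align}\label{eq_exponents}
1+\eta=\liminf_{|x|\to\infty}\frac{-\log G(x)}{\log|x|},\qquad \frac1\delta=\liminf_{h\downarrow0}\frac{\log M(\beta_c,h)}{\log h}.
\end{align}

\begin{theorem}[Hyperscaling in three dimensions]\label{thm_hyper}
For the nearest-neighbour Ising model on $\Z^3$,
\[
\delta=\frac{5-\eta}{1+\eta},
\]
which is \eqref{eq_hyper}. If the first lower limit in \eqref{eq_exponents} is a limit, then so is the second.
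\end{theorem}
\begin{proof}
The number $a_*=1+\eta$ is the supremum of all $a$ with $G(x)=O(|x|^{-a})$. Likewise, $1/\delta$ is the supremum of all $\theta$ with $M(\beta_c,h)=O(h^\theta)$. By (F3) and (F4), $1\le a_*\le3/2$. Every $a\in(0,a_*)$ therefore satisfies the hypothesis of Theorem~\ref{thm_transfer}(a), and so $1/\delta\ge a_*/(6-a_*)$.

If this inequality were strict, Theorem~\ref{thm_transfer}(b) would give $G(x)=O(|x|^{-a})$ for some $a>a_*$, which is impossible. Finally, if the first lower limit is a limit, Theorem~\ref{thm_transfer}(c) applies to every $a\in(a_*,6)$. The upper limit of $\log M/\log h$ is then at most $a_*/(6-a_*)$.
\end{proof}

Inserting the infrared bound gives explicit estimates.

\begin{corollary}\label{cor_explicit}
\begin{enumerate}[(a)]
\item For $d=3$ and all $\beta,h>0$, $M(\beta,h)\le C\big(h^{1/5}+(\beta-\beta_c)_+^{1/4}\big)$.
\item For $d=4$ and $0<h\le1/2$, $M(\beta_c,h)\le C\big(h\log(1/h)\big)^{1/3}$.
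\end{enumerate}
\end{corollary}
\begin{proof}
For $\beta\le\beta_c$, part (a) follows from (F1), (F3) and Theorem~\ref{thm_transfer}(a) with $a=1$. For $\beta>\beta_c$ we use the extrapolation principle of \citet{AF1986}. On a torus, the sign of the third cumulants gives $\partial_\beta M\le2dM\partial_hM$. Put $m=M(\beta,h)$ and $f(u)=M(\beta-u,h+2dmu)$. Then $f(0)=m$ and $f'\ge2d(m-f)\partial_hM$, so $f\ge m$. At positive fields the torus magnetization converges, locally uniformly in the field, to that of $\Z^d$. Hence on $\Z^3$,
\[
m\le M\big(\beta_c,h+6(\beta-\beta_c)m\big)\le C\big(h+(\beta-\beta_c)m\big)^{1/5},
\]
which proves (a).

For (b), $\mu$ is concave by (F1), so $\mu'(h)\le1/h$. Theorem~\ref{thm_diff} and Lemma~\ref{lem_bubble} with $a=2$ give $(\mu^{3/4})'\le Ch^{-3/4}\log^{1/4}(1/h)$ in every box. Integrate and let the box grow.
\end{proof}

\subsection{Gap exponents and the Lee--Yang gap}\label{sect_gap}
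Let $\beta<\beta_c$. The Lee--Yang gap $\alpha(\beta)$ is the infimum over boxes of the first zero $a_1$ in (F6). \citet{JN2024} showed that it is the radius of analyticity of the pressure at $h=0$. For $\ell\ge1$, put
\[
\chi^{[\ell]}=\sum_{x\in\Z^d}G(x)e^{|x|/\ell}.
\]
The following theorem is the counterpart, for the Ising model, of the factorial bound of \citet{TKBW2026}.

\begin{theorem}[Cumulants of all orders]\label{thm_all}
There is a constant $C_d$, depending only on $d$, such that for all $\beta<\beta_c$, $k\ge1$ and $\ell\ge1$,
\begin{align}\label{eq_all}
\chi\Big(\frac{\chi^3}{96B}\Big)^{k-1}\le\frac{U_{2k}}{(2k-1)!}\le\chi^{[\ell]}\big(C_d\,\ell^d\chi^{[\ell]}\big)^{k-1}.
\end{align}
Moreover, $\chi^3/(96B)\le\alpha(\beta)^{-2}\le C_d\,\ell^d\chi^{[\ell]}$.
\end{theorem}
\begin{proof}
The upper bound in \eqref{eq_all} is proved in Appendix~\ref{app_all}. For the rest, work in a box $\Lambda$ and put $s_k=2\sum_ja_j^{-2k}$. Expanding the logarithm in (F6) and using the signs in (F5), we get
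\[
(2k-1)!\,s_k=\sum_{x_1,\dots,x_{2k}\in\Lambda}|\kappa_\Lambda(x_1,\dots,x_{2k})|\le|\Lambda|U_{2k}.
\]
The inequality is the monotonicity in (F5). Proposition~\ref{prop_tree} and Jensen's inequality give
\[
\frac{s_2}{s_1}\ge\frac{(s_1/|\Lambda|)^3}{96B}.
\]
Jensen's inequality for the weights $2a_j^{-2}/s_1$ gives $s_k\ge s_1(s_2/s_1)^{k-1}$, and clearly $a_1^{-2}\ge s_2/s_1$. Both lower bounds follow because $s_1/|\Lambda|\to\chi$. The upper bound on $\alpha(\beta)^{-2}$ follows from $a_1^{-2k}\le s_k$ and \eqref{eq_all} on letting $k\to\infty$.
\end{proof}

Let $\xi$ be the correlation length, defined by $\xi^{-1}=-\lim_nn^{-1}\log G(ne_1)$, and let $\epsilon=\beta_c-\beta$.

\begin{corollary}\label{cor_gap}
Let $d=3$. Suppose that $\chi=\epsilon^{-\gamma+o(1)}$ and $\xi=\epsilon^{-\nu+o(1)}$ as $\epsilon\downarrow0$, with $\nu>0$ and $\gamma=(2-\eta)\nu$. Then for every $k\ge1$,
\[
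U_{2k}=\epsilon^{-\gamma-2(k-1)\Delta+o(1)},\qquad\alpha(\beta)=\epsilon^{\Delta+o(1)},\qquad\text{where }\Delta=\frac{\gamma+3\nu}2=\frac{\gamma\delta}{\delta-1}.
\]
\end{corollary}
\begin{proof}
The two-point function is at most its critical value, so Lemma~\ref{lem_bubble} applies with any $a\in(0,1+\eta)$, uniformly in $\beta$. It gives $\chi^3/B\ge c\chi^{(6-a)/(3-a)}$. Hence
\[
\chi^3/B\ge\epsilon^{-\gamma(5-\eta)/(2-\eta)+o(1)}.
\]
By Griffiths' inequalities, $G(ne_1)$ is supermultiplicative in $n$. With (F2) this gives $G(x)\le e^{-|x|/\xi}$. For $\ell=\xi\log^2\xi$ and large $\xi$,
\[
\chi^{[\ell]}\le e\chi+\sum_{|x|>\ell}e^{-|x|/(2\xi)}\le3\chi ,
\]
so $\ell^3\chi^{[\ell]}=\epsilon^{-\gamma-3\nu+o(1)}$. Under Fisher's relation, $\gamma(5-\eta)/(2-\eta)=\gamma+3\nu$, and the two sides of Theorem~\ref{thm_all} match. The second expression for $\Delta$ follows from Theorem~\ref{thm_hyper}.
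\end{proof}

\section{Discussion and outlook}\label{sect_disc}
We have shown that the critical two-point function of the three-dimensional Ising model determines its critical isotherm, as hyperscaling predicts. The cluster estimates hold on arbitrary graphs. The dimension enters only when the bubble is compared with the susceptibility and through the known facts (F2)--(F4).

Several questions remain. We have not shown that the lower limit defining $\eta$ is a limit. Corollary~\ref{cor_gap} is conditional on the existence of $\gamma$ and $\nu$ and on Fisher's relation, all of which concern the two-point function alone. The hyperscaling relation for the specific heat is not addressed.

We expect that $U_4$ is also bounded above by a constant times $\chi^4/B$, and that the lower bound in \eqref{eq_all} is sharp up to a factor $C^k$ in every dimension. Such an estimate would give the equality of the gap exponents without Fisher's relation.

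\begin{thebibliography}{99}\small
\bibitem[Aizenman(1982)]{Aizenman1982} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.}, 86:1--48, 1982.
\bibitem[Aizenman and Duminil-Copin(2021)]{AD2021} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.}, 194:163--235, 2021.
\bibitem[Aizenman and Fern\'andez(1986)]{AF1986} M. Aizenman and R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.}, 44:393--454, 1986.
\bibitem[Aizenman et~al.(2015)]{ADS2015} M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.}, 334:719--742, 2015.
\bibitem[Baker(1977)]{Baker1977} G. A. Baker, Jr. Analysis of hyperscaling in the Ising model by the high-temperature series method. \emph{Phys. Rev. B}, 15:1552, 1977.
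\bibitem[Borgnia et~al.(2026)]{BCS2026} N. Borgnia, J.-H. Chung and J. Shapiro. Comparing the Lee--Yang gap with the mass gap in the sub-critical planar Ising model. arXiv:2609.25348, 2026.
\bibitem[Buckingham and Gunton(1969)]{BG1969} M. J. Buckingham and J. D. Gunton. Correlations at the critical point of the Ising model. \emph{Phys. Rev.}, 178:848, 1969.
\bibitem[Camia et~al.(2014)]{CGN2014} F. Camia, C. Garban and C. M. Newman. The Ising magnetization exponent on $\Z^2$ is $1/15$. \emph{Probab. Theory Related Fields}, 160:175--187, 2014.
\bibitem[Camia et~al.(2023)]{CJN2023} F. Camia, J. Jiang and C. M. Newman. Monotonicity of Ursell functions in the Ising model. \emph{Comm. Math. Phys.}, 401, 2023. arXiv:2207.12247.
\bibitem[Duminil-Copin and Panis(2025)]{DP2025} H. Duminil-Copin and R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.}, 406, 2025.
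\bibitem[Fisher(1969)]{Fisher1969} M. E. Fisher. Rigorous inequalities for critical-point correlation exponents. \emph{Phys. Rev.}, 180:594, 1969.
\bibitem[Friedli and Velenik(2017)]{FV2017} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.
\bibitem[Fr\"ohlich et~al.(1976)]{FSS1976} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.}, 50:79--95, 1976.
\bibitem[Glimm and Jaffe(1975)]{GJ1975} J. Glimm and A. Jaffe. Absolute bounds on vertices and couplings. \emph{Ann. Inst. H. Poincar\'e A}, 22:97--107, 1975.
\bibitem[Griffiths et~al.(1970)]{GHS1970} R. B. Griffiths, C. A. Hurst and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.}, 11:790--795, 1970.
\bibitem[Jiang and Newman(2024)]{JN2024} J. Jiang and C. M. Newman. Thermodynamic limit of the first Lee--Yang zero. \emph{Comm. Pure Appl. Math.}, 77, 2024. arXiv:2210.03602.
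\bibitem[Jovanovi\'c et~al.(2015)]{JHR2015} S. Jovanovi\'c, J. Hertz and S. Rotter. Cumulants of Hawkes point processes. \emph{Phys. Rev. E}, 91:042802, 2015.
\bibitem[Lee and Yang(1952)]{LY1952} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions II. \emph{Phys. Rev.}, 87:410, 1952.
\bibitem[Lyons et~al.(2003)]{LPS2003} R. Lyons, Y. Peres and O. Schramm. Markov chain intersections and the loop-erased walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 39:779--791, 2003.
\bibitem[Messager and Miracle-Sol\'e(1977)]{MMS1977} A. Messager and S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.}, 17:245--262, 1977.
\bibitem[Shlosman(1986)]{Shlosman1986} S. B. Shlosman. Signs of the Ising model Ursell functions. \emph{Comm. Math. Phys.}, 102:679--686, 1986.
\bibitem[Tang et~al.(2026)]{TKBW2026} Y. Tang, C. Kresin, B. Baeumer and T. Wang. Spectral analysis of multivariate stationary Hawkes processes. arXiv:2604.10376, 2026.
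\bibitem[Widom(1965)]{Widom1965} B. Widom. Surface tension and molecular correlations near the critical point. \emph{J. Chem. Phys.}, 43:3892, 1965.
\end{thebibliography}

\appendix
\appendixpage

\section{Results concerning random current clusters}\label{app_currents}
This appendix collects standard material \citep{Aizenman1982,ADS2015,AD2021} in the form that we need.

\subsection{Switching and the cluster representation}
A current on $F\subset E$ is a function $n:F\to\{0,1,2,\dots\}$, with weight $w(n)=\prod_eJ_e^{n_e}/n_e!$. Its set of sources $\partial n$ consists of the vertices at which the total incident current is odd. We write $xy$ for $\{x\}\triangle\{y\}$, and put $Z_F=\sum w(n)$, the sum being over sourceless currents on $F$. Expanding the Boltzmann weights gives $G(x,y)=Z_E^{-1}\sum_{\partial n=xy}w(n)$. For currents on $E$, set
\[
\Q^{A_1,A_2}[\Phi]=Z_E^{-2}\sum_{\partial n_1=A_1,\ \partial n_2=A_2}w(n_1)w(n_2)\Phi(n_1,n_2).
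\]
Thus $\Q^{\emptyset,\emptyset}$ is a probability measure, and $\Q^{xy,zt}$ has total mass $G(x,y)G(z,t)$.

The cluster $\mathcal C_n(x)$ is the set of vertices joined to $x$ by edges with $n_e>0$. It contains an even number of sources of $n$. Unless stated otherwise, the symbol $\leftrightarrow$ refers to connection in $n_1+n_2$. If a cluster of $n_1+n_2$ is prescribed to be $S$, both currents vanish on the edges leaving $S$. The sum over currents then factorizes into a sum inside $S$ and a sum outside $S$. We call this conditioning on the cluster.

\begin{lemma}[Switching]\label{lem_switch}
Let $F\subset E$. Consider the sum of
\[
w(n_1)w(n_2)\,\Phi(n_1+n_2)\,\one\{x\leftrightarrow y\text{ using edges of }F\}
\]
over currents $n_1$ on $F$ and $n_2$ on $E$ with sources $A_1$ and $A_2$. It is unchanged when the sources are replaced by $A_1\triangle xy$ and $A_2\triangle xy$.
\end{lemma}
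\begin{proof}
Fix $m=n_1+n_2$ and view it as a multigraph. Since $w(n_1)w(n_2)=w(m)\prod_e\binom{m_e}{n_{1,e}}$, the sum counts the subgraphs of $m|_F$ whose set of odd vertices is $A_1$. Symmetric difference with a fixed path from $x$ to $y$ in $m|_F$ is a bijection onto the subgraphs whose set of odd vertices is $A_1\triangle xy$.
\end{proof}

For functions $\Phi$ of $n_1+n_2$, the lemma gives
\begin{align}\label{eq_one}
\Q^{xy,\emptyset}[\Phi\,\one\{v\leftrightarrow x\}]=\Q^{xv,vy}[\Phi].
\end{align}
It also gives the cluster representation of the fourth cumulant \citep{Aizenman1982}, valid with repeated vertices as well:
\begin{align}\label{eq_k4}
-\kappa(x,y,z,t)=2\,\Q^{xy,zt}[x\leftrightarrow z].
\end{align}
The next tree bound appears in the appendix of \citet{AD2021}.

\begin{lemma}\label{lem_two}
For all $x,y,u,v\in V$,
\[
\Q^{xy,\emptyset}[u\leftrightarrow x,\ v\leftrightarrow x]\le G(x,u)G(u,v)G(v,y)+G(x,v)G(v,u)G(u,y).
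\]
\end{lemma}
\begin{proof}
By \eqref{eq_one}, the left-hand side is $\Q^{xv,vy}[u\leftrightarrow v]$. Let $K$ be the complement of the cluster of $u$. Conditioning on that cluster,
\begin{align*}
\Q^{xv,vy}[u\leftrightarrow v]&=\Q^{\emptyset,\emptyset}\big[G(x,v)G(v,y)-G_K(x,v)G_K(v,y)\big]\\
&\le G(v,y)\,\Q^{\emptyset,\emptyset}\big[G(x,v)-G_K(x,v)\big]+G(x,v)\,\Q^{\emptyset,\emptyset}\big[G(v,y)-G_K(v,y)\big],
\end{align*}
because $0\le G_K\le G$. The same conditioning and \eqref{eq_one} give
\[
\Q^{\emptyset,\emptyset}\big[G(x,v)-G_K(x,v)\big]=\Q^{xv,\emptyset}[u\leftrightarrow v]=G(x,u)G(u,v).
\]
The second term is treated in the same way.
\end{proof}

\subsection{The backbone}
Fix an order on $E$, and let $\partial n=xy$. Call an edge $e$ odd if $n_e$ is odd. Start at $x$. At the current vertex, inspect the incident edges that have not yet been inspected, in order, and cross the first odd one. Stop when all edges at the current vertex have been inspected and none is left to cross. By parity, the walk can stop only at $y$. The resulting trail $\Gamma(n)=(\Gamma_0,\Gamma_1,\dots)$ is the backbone. The rule does not refer to $y$, and the trail may visit $y$ before it ends.

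Let $\omega$ be either a complete backbone or an initial segment stopped on arrival at some vertex, and let $u$ be its last vertex. The set $\bar\omega$ of edges inspected so far is determined by $\omega$. The exploration begins with $\omega$ exactly when $n$ is odd on the edges of $\omega$ and even on the rest of $\bar\omega$. Let $b(\omega)$ be the total weight of such currents on $\bar\omega$. The restriction of $n$ to $E\setminus\bar\omega$ is then an arbitrary current with sources $uy$. In particular, summing over complete backbones from $x$ to $y$,
\begin{align}\label{eq_rho}
G(x,y)=\sum_{\omega}\rho(\omega),\qquad\rho(\omega)=b(\omega)\,\frac{Z_{E\setminus\bar\omega}}{Z_E}.
\end{align}

\section{Proof of Proposition~\ref{prop_tree}}\label{app_tree}
Consider the finite measure
\[
\mathrm M=\sum_{x,y,z,t\in V}\Q^{xy,\emptyset}\otimes\Q^{zt,\emptyset}
\]
on tuples $(x,y,z,t,n_1,n_2,n_3,n_4)$. Put $\mathcal C=\mathcal C_{n_1+n_2}(x)$ and $\mathcal C'=\mathcal C_{n_3+n_4}(z)$. Let $H$ be the event that the backbone $\Gamma(n_1)$, started at $x$, visits $\mathcal C'$. We first bound $\mathrm M[H]$ from above by the cumulant, and then from below by trees.

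\begin{lemma}\label{lem_hit}
$\mathrm M[H]\le\sum_{x,y,z,t}|\kappa(x,y,z,t)|$.
\end{lemma}
\begin{proof}
Fix $x,y,z,t$ and a complete backbone $\omega$ from $x$ to $y$. Put $F=E\setminus\bar\omega$ and
\[
I(\omega)=\Q^{zt,\emptyset}[\text{the cluster of $z$ contains a vertex of }\omega].
\]
Let $S$ range over the vertex sets that contain $z$ and $t$ but no vertex of $\omega$. Every edge of $\bar\omega$ has an endpoint on $\omega$, so all edges inside $S$ belong to $F$. Let $W(S)$ be the total weight of the pairs of currents inside $S$, with sources $\emptyset$ and $zt$, whose sum connects all of $S$. Write $F-S$ for the set of edges of $F$ with no endpoint in $S$, and put
\[
p(S)=\frac{Z_{E-S}}{Z_E},\qquad q(S)=\frac{Z_{F-S}}{Z_F}.
\]
Condition on the cluster of $z$, first for two currents on $E$ and then for two currents on $F$. This gives
\begin{align}\label{eq_pq}
\sum_SW(S)p(S)^2=G(z,t)-I(\omega),\qquad\sum_SW(S)q(S)^2\le G(z,t).
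\end{align}
Indeed, the second sum is at most the two-point function of the graph $(V,F)$, which is at most $G(z,t)$ by (F1).

Now consider $(n_1,n_2)$ under $\Q^{xy,zt}$, with $\Gamma(n_1)=\omega$. The restriction $n_1|_F$ is sourceless. If $x\not\leftrightarrow z$, then the cluster of $z$ in $n_1|_F+n_2$ contains no vertex of $\omega$. We condition on this cluster, for which one current lives on $F$ and the other on $E$, and obtain
\[
\Q^{xy,zt}[\Gamma(n_1)=\omega,\ x\not\leftrightarrow z]\le\rho(\omega)\sum_SW(S)p(S)q(S)\le\rho(\omega)\Big(G(z,t)-\frac{I(\omega)}2\Big).
\]
The last step uses $2pq\le p^2+q^2$ and \eqref{eq_pq}. Summing over $\omega$ and using \eqref{eq_rho} and \eqref{eq_k4}, we get
\[
|\kappa(x,y,z,t)|=2\,\Q^{xy,zt}[x\leftrightarrow z]\ge\sum_\omega\rho(\omega)I(\omega).
\]
The sum of the right-hand side over $x,y,z,t$ is $\mathrm M[H]$.
\end{proof}

By \eqref{eq_one}, $\mathrm M[v\in\mathcal C\cap\mathcal C']=\chi(v)^4$. The next lemma shows that at least half of this mass lies in $H$. As in \citet{LPS2003}, the reason is that two of the four arms at $v$ are exchangeable.

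\begin{lemma}\label{lem_half}
For every $v\in V$, $\mathrm M[H,\ v\in\mathcal C\cap\mathcal C']\ge\chi(v)^4/2$.
\end{lemma}
\begin{proof}
Fix $x$, $y$ and a vertex set $S\ni v$. If $\partial n_1=xv$, the backbone from $x$ ends at $v$, so it visits $S$. Let $\omega_S(n_1)$ be its initial segment up to the first arrival in $S$. Let $D_S$ be the event that $v\leftrightarrow y$ in $n_1+n_2$ without using the edges inspected along $\omega_S(n_1)$. We claim that
\begin{align}\label{eq_claim}
\Q^{xv,vy}[D_S]\le\Q^{xy,\emptyset}[\Gamma(n_1)\text{ visits }S,\ v\leftrightarrow x].
\end{align}

To see this, fix $\omega_S(n_1)=\omega$, with last vertex $u$, and fix $n_1$ on $\bar\omega$. On $F=E\setminus\bar\omega$, the current $n_1$ is arbitrary with sources $uv$, while $n_2$ is arbitrary on $E$ with sources $vy$. The event $D_S$ says that $v\leftrightarrow y$ using edges of $F$. Lemma~\ref{lem_switch} changes these sources to $uy$ and $\emptyset$ and preserves the connection. After we restore the fixed values on $\bar\omega$, the first current has sources $xy$ and its backbone begins with $\omega$. That backbone visits $S$, and $v\leftrightarrow y\leftrightarrow x$. Different segments $\omega$ give disjoint sets of currents, since $\omega$ is recovered by stopping the backbone at its first arrival in $S$. This proves \eqref{eq_claim}.

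Apply \eqref{eq_one} to $(n_3,n_4)$, and then apply \eqref{eq_claim} with $S=\mathcal C_{n_3+n_4}(v)$. We obtain
\[
\mathrm M[H,\ v\in\mathcal C\cap\mathcal C']\ge\sum_{x,y,z,t}\Q^{xv,vy}\otimes\Q^{zv,vt}[D_S]=\chi(v)^4\,\mathrm P[D_S].
\]
Under the probability measure $\mathrm P$, the four pairs $(x,n_1)$, $(y,n_2)$, $(z,n_3)$, $(t,n_4)$ are independent. Each has the law that gives mass $w(n)\one\{\partial n=uv\}/(Z_E\chi(v))$ to the pair $(u,n)$.

Let $\tau$, $\tau_2$ and $\tau_4$ be the first times at which $\Gamma(n_1)$ visits $S$, $\mathcal C_{n_2}(v)$ and $\mathcal C_{n_4}(v)$, respectively. Since $\mathcal C_{n_4}(v)\subset S$, we have $\tau\le\tau_4$. Given $(x,n_1)$, the times $\tau_2$ and $\tau_4$ are independent and identically distributed. Hence
\[
\mathrm P[\tau\le\tau_2]\ge\mathrm P[\tau_4\le\tau_2]\ge\tfrac12 .
\]
Every edge inspected along $\omega_S(n_1)$ has an endpoint among $\Gamma_0,\dots,\Gamma_{\tau-1}$. If $\tau\le\tau_2$, none of these vertices lies in $\mathcal C_{n_2}(v)$, so no edge inside that cluster has been inspected. The cluster contains $y$, because $\partial n_2=vy$. Thus $\tau\le\tau_2$ implies $D_S$.
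\end{proof}

We can now finish the proof. Let
\[
N=\sum_{v\in V}\frac{\one\{v\in\mathcal C\cap\mathcal C'\}}{B(v)},\qquad\Sigma=\sum_{v\in V}\frac{\chi(v)^4}{B(v)}.
\]
Lemma~\ref{lem_half} gives $\mathrm M[N\one_H]\ge\Sigma/2$. Apply Lemma~\ref{lem_two} to both $\mathcal C$ and $\mathcal C'$, and sum over the four leaves:
\[
\mathrm M[N^2]\le4\sum_{u,v}\frac{\chi(u)^2}{B(u)}\,\frac{\chi(v)^2}{B(v)}\,G(u,v)^2\le4\sum_{u,v}\frac{\chi(v)^4}{B(v)^2}\,G(u,v)^2=4\Sigma .
\]
The second inequality uses $2ab\le a^2+b^2$ and the symmetry of $G$. By the Cauchy--Schwarz inequality,
\[
\mathrm M[H]\ge\frac{\mathrm M[N\one_H]^2}{\mathrm M[N^2]}\ge\frac\Sigma{16}.
\]
Together with Lemma~\ref{lem_hit}, this proves the proposition.\qed

\section{Proof of Theorem~\ref{thm_diff}}\label{app_diff}
Add a ghost vertex $g$, joined to every $x\in V$ with coupling $h$. In this appendix, $\Q$ refers to the enlarged graph. Its two-point function equals $\langle\sigma_x\rangle_h$ at $(x,g)$ and $\langle\sigma_x\sigma_y\rangle_h$ at $(x,y)\in V^2$. Let $K\subset V$ be the complement of the cluster of $g$, and let $\E$ denote expectation under $\Q^{\emptyset,\emptyset}$. The model induced on $K$ has zero field.

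By Lemma~\ref{lem_switch}, $\langle\sigma_x\rangle_h\langle\sigma_y\rangle_h=\Q^{xy,\emptyset}[y\leftrightarrow g]$. Conditioning on the cluster of $g$ therefore gives
\[
\langle\sigma_x\sigma_y\rangle_h-\langle\sigma_x\rangle_h\langle\sigma_y\rangle_h=\Q^{xy,\emptyset}[y\not\leftrightarrow g]=\E\,G_K(x,y).
\]
Summing over $x$ and $y$,
\begin{align}\label{eq_muprime}
\mu'(h)=\frac1{|V|}\,\E\sum_{v\in K}\chi_K(v).
\end{align}
The same conditioning, together with \eqref{eq_k4} on $K$, gives
\begin{align}\label{eq_kappaK}
\E\,|\kappa_K(x,y,z,t)|=2\,\Q^{xy,zt}[x\leftrightarrow z,\ x\not\leftrightarrow g].
\end{align}

Fix $x$, and take a tuple $(y,z,t,n_1,n_2)$ that contributes to the right-hand side of \eqref{eq_kappaK}. The cluster $S$ of $x$ contains $y$, $z$ and $t$, and both currents vanish on all edges from $S$ to $g$. Add one unit to $n_1$ on the edge $\{y,g\}$. Add one unit to $n_2$ on $\{z,g\}$ and another on $\{t,g\}$. The new currents have sources $xg$ and $\emptyset$.

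From the new currents we recover $S$, as the cluster of $x$ when ghost edges are ignored. The ghost edges at $S$ then determine $y$, the unordered pair $\{z,t\}$, and the old currents. If $z\ne t$, the new pair has two preimages and its weight is $h^3$ times the old weight. If $z=t$, it has one preimage and its weight is $h^3/2$ times the old weight. In both cases the preimages have total weight $2h^{-3}$ times that of the new pair. Consequently,
\[
\sum_{y,z,t\in V}\E\,|\kappa_K(x,y,z,t)|\le\frac4{h^3}\,\Q^{xg,\emptyset}[1]=\frac4{h^3}\,\langle\sigma_x\rangle_h .
\]
Sum over $x$ and apply Proposition~\ref{prop_tree} to the graph induced by $K$:
\begin{align}\label{eq_mulower}
\mu(h)\ge\frac{h^3}{64}\,\frac1{|V|}\,\E\sum_{v\in K}\frac{\chi_K(v)^4}{\varphi(\chi_K(v))}.
\end{align}

Let $Y=\chi_K(v)$, where $v$ is uniform on $V$ and independent of $K$. By \eqref{eq_muprime}, $\E Y=2s$, so $\E[Y\one\{Y\ge s\}]\ge s$. Since $s^3/\varphi(s)$ is nondecreasing,
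\[
\E\Big[\frac{Y^4}{\varphi(Y)}\,\one\{Y\ge s\}\Big]\ge\frac{s^3}{\varphi(s)}\,\E[Y\one\{Y\ge s\}]\ge\frac{s^4}{\varphi(s)}.
\]
Inserting this in \eqref{eq_mulower} completes the proof.\qed

\section{Proof of the upper bound in Theorem~\ref{thm_all}}\label{app_all}
We split each cumulant into two smaller ones, sum along the edge that joins them, and count the resulting binary trees. The splitting inequality is a restatement of the monotonicity theorem of \citet{CJN2023}.

\begin{lemma}\label{lem_split}
For even $n\ge4$,
\[
|\kappa(x_1,\dots,x_n)|\le\sum_{I\subset\{3,\dots,n\}}|\kappa(x_1,x_I)|\,|\kappa(x_2,x_{I^c})|,
\]
where $x_I=(x_i)_{i\in I}$ and $I^c=\{3,\dots,n\}\setminus I$.
\end{lemma}
\begin{proof}
It suffices to treat a finite graph, which we regard as complete by allowing zero couplings. The product rule for cumulants gives
\[
\mathrm{cum}(\sigma_{x_1}\sigma_{x_2},\sigma_{x_3},\dots,\sigma_{x_n})=\kappa(x_1,\dots,x_n)+\sum_I\kappa(x_1,x_I)\kappa(x_2,x_{I^c}).
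\]
The left-hand side is $\partial\kappa(x_3,\dots,x_n)/\partial J_{x_1x_2}$ if $x_1\ne x_2$, and zero otherwise. Multiply the identity by $(-1)^{n/2}$. By (F5), the left-hand side and all the products become nonnegative, and the first term on the right becomes $-|\kappa(x_1,\dots,x_n)|$.
\end{proof}

The lemma provides no decay in $x_1-x_2$. We therefore split only at pairs that are close together, and keep track of distances with a weight. Let $\psi(z)=1+|z|/\ell$, and note that
\[
L:=\sum_{z\in\Z^d}\psi(z)^{-d-1}\le C\ell^d .
\]
Let $\Psi(x_1,\dots,x_n)$ be the minimum of $\prod_{\{i,j\}\in T}\psi(x_i-x_j)$ over all trees $T$ on $\{1,\dots,n\}$. For $q\ge d+1$, define
\[
c_n(q)=\frac1{(n-1)!}\sum_{x_2,\dots,x_n}|\kappa(0,x_2,\dots,x_n)|\,\Psi(0,x_2,\dots,x_n)^{q-d-1}.
\]

Let $n\ge4$ be even, and set
\[
m=\lfloor n/4\rfloor\ge n/6,\qquad q'=q\,\frac{n-m}{n-m-1}.
\]
Consider any of the $m$ shortest edges $\{i,j\}$ of an optimal tree. At least $n-m$ edges of the tree are no shorter than it, so $\psi(x_i-x_j)^{n-m}\le\Psi$. Since $q'/(n-m)=q'-q$, this reads $\psi(x_i-x_j)^{q'}\le\Psi^{q'-q}$. Hence
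\[
\Psi^{q-d-1}\le\frac1m\sum_{i<j}\Psi^{q'-d-1}\,\psi(x_i-x_j)^{-q'}.
\]
By permutation and translation invariance, the $\binom n2$ pairs contribute equally to $c_n(q)$, and $\binom n2/m\le3(n-1)$. For the pair $\{1,2\}$, use Lemma~\ref{lem_split} together with
\[
\Psi(x_1,\dots,x_n)\le\Psi(x_1,x_I)\,\Psi(x_2,x_{I^c})\,\psi(x_1-x_2).
\]
The sum over $x_2-x_1$ gives the factor $L$. There are $\binom{n-2}{n_1-1}$ sets $I$ of size $n_1-1$, so the factorials cancel and
\begin{align}\label{eq_rec}
c_n(q)\le3L\sum_{\substack{n_1+n_2=n\\ n_1,n_2\ge2\text{ even}}}c_{n_1}(q')\,c_{n_2}(q').
\end{align}

Let $T_k\le4^{k-1}$ be the number of rooted plane binary trees with $k$ leaves, so that $T_1=1$ and $T_k=\sum_{k_1+k_2=k}T_{k_1}T_{k_2}$. We claim that for all $k\ge1$ and $q\ge d+1$,
\begin{align}\label{eq_ind}
c_{2k}(q)\le T_k\,(3L)^{k-1}\big(\chi^{[\ell]}\big)^k\exp\big\{6q^{5/4}(2k-\tfrac53)\big\}.
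\end{align}
For $k=1$, this follows from $\sup_{u\ge0}(1+u)^qe^{-u}\le q^q\le\exp(2q^{5/4})$. For $n=2k\ge4$, insert the induction hypothesis in \eqref{eq_rec}. It remains to check that $(q')^{5/4}(n-\frac{10}3)\le q^{5/4}(n-\frac53)$. By Bernoulli's inequality and $n-m\ge3n/4$,
\[
\Big(\frac q{q'}\Big)^{5/4}\ge1-\frac5{4(n-m)}\ge1-\frac5{3n}\ge\frac{n-10/3}{n-5/3}.
\]
This proves \eqref{eq_ind}.

Finally, $U_{2k}=(2k-1)!\,c_{2k}(d+1)$. For $k\ge2$, the exponential factor in \eqref{eq_ind} is then at most $\exp\{24(d+1)^{5/4}(k-1)\}$, which gives the upper bound in \eqref{eq_all}. For $k=1$, that bound is simply $\chi\le\chi^{[\ell]}$.\qed

\end{document}
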